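\documentclass[a4paper]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{Def}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hu}{\widehat{u}}
\newcommand{\dist}{\operatorname{dist}}

\title[The Ising model on plane tessellations]{Sharp bounds on the critical temperature of the Ising model on general plane tessellations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the Ising model on an arbitrary triangulation of the plane with the Ising model on the triangular lattice, whose critical coupling is $\be_3=\frac14\log 3$, and obtain three results. First, if the dual of the triangulation is transient, then there is spontaneous magnetization at $\be_3$ itself. Second, if the dual is nonamenable, then the critical coupling is strictly smaller than $\be_3$. Third, if all vertex-degrees are at least 6, then the critical coupling is at most $\be_3$. The constant $\be_3$ is optimal in each statement. These are the Ising counterparts of percolation questions of Benjamini, of Benjamini and Schramm, and of Angel, Benjamini and Horesh. They need no periodicity and no upper bound on vertex-degrees, and they extend to tessellations with faces of bounded degree.
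\end{abstract}

\maketitle

\section{Introduction}
A \emph{tessellation} is an infinite connected simple graph embedded in the plane, in such a way that every compact set meets finitely many edges and every face is the interior of a cycle. It is a \emph{$k$-tessellation} if its faces have degree at most $k$, and a \emph{triangulation} if $k=3$. The critical point of the Ising model is known exactly for the regular tessellations \cite{On,Ho}, and more generally for doubly periodic ones \cite{CD}. Without periodicity one cannot hope for a formula, and one asks instead how the critical point is constrained by the large-scale geometry.

For site percolation on triangulations, three questions of this kind have guided the subject. Each compares a general triangulation with the triangular lattice $\TT$, whose threshold is $1/2$.
\begin{itemize}
\item Does a transient triangulation of bounded degree percolate at the critical point of $\TT$? This was conjectured by Benjamini \cite{Be}.
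\item Does a nonamenable triangulation have a critical point strictly below that of $\TT$? This was conjectured by Benjamini and Schramm \cite{BS1}.
\item Does $\TT$ have the largest critical point among triangulations of minimum degree at least 6? This was asked by Angel, Benjamini and Horesh \cite{ABH}, together with similar questions about bond percolation and self-avoiding walks.
\end{itemize}
We refer to \cite{HP} and to the recent preprint \cite{Site} for results on site percolation. In that model the value $1/2$ is singled out on every triangulation by the symmetry between open and closed sites. The Ising model has no such symmetry, since the dual of a triangulation is a cubic graph.

In this article we answer the three questions for the Ising model. Let $\be_k>0$ be defined by
\begin{equation}\label{eq:betak}
\tanh(2\be_k)=\cos(\pi/k).
\end{equation}
The values $\be_3=\frac14\log3$, $\be_4=\frac12\log(1+\sqrt2)$ and $\be_6=\frac12\log(2+\sqrt3)$ are the critical couplings of the triangular, square and hexagonal lattices. We say that a tessellation $G$ is \emph{ordered} at $\be$ if its Ising model with coupling $\be$ has positive spontaneous magnetization. We denote by $\be_c(G)$ the infimum of such $\be$, and by $G^*$ the dual of $G$.

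\begin{theo}\label{theo:main}
Let $k\geq3$ and let $G$ be a $k$-tessellation.
\begin{itemize}
\item[(i)] If the simple random walk on $G^*$ is transient, then $G$ is ordered at $\be_k$.
\item[(ii)] If $G^*$ is nonamenable, then $\be_c(G)<\be_k$.
\item[(iii)] If every face has degree exactly $k$ and every vertex has degree at least $d$, where $(k,d)\in\{(3,6),(4,4),(6,3)\}$, then $\be_c(G)\leq\be_k$.
\end{itemize}
\end{theo}

When $G$ has bounded vertex-degrees it is roughly isometric to $G^*$, so that the hypotheses of (i) and (ii) can be stated for $G$ instead of $G^*$. In (iii), equality holds for the three regular lattices. We will also show that $\be_3$ cannot be replaced by a smaller constant in (i) or (ii), even if all vertex-degrees are 6 or 7 (Proposition~\ref{prop:sharp}).

Our strategy has two steps. We first prove a single criterion (Theorem~\ref{theo:barrier}): the Ising model is ordered as soon as the dual carries a \emph{barrier}, which is a bounded function that vanishes on an infinite connected set and is subharmonic up to a drift term. The allowed drift depends only on $k$ and $\be$, and it changes sign at $\be_k$. We then construct a barrier in each of the three situations of Theorem~\ref{theo:main}. This second step involves only random walks.\\

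\noindent\textbf{Relation with other results on the planar Ising model.}
The closest earlier work is that of Lis \cite{Lis1}; see also \cite{Lis2}. He bounded the norm of the Kac--Ward operator of an arbitrary planar graph, and deduced spontaneous magnetization, for graphs satisfying regularity assumptions, under a local condition on the couplings. For a constant coupling on a $k$-tessellation this condition is $\be>\be_k$. Thus the constant $\be_k$ already appears in his work, and statement (iii) is close to it. Statements (i) and (ii) concern couplings $\be\leq\be_k$, for which the norm bound gives no decay and the answer depends on the global geometry.

Our proof of the criterion uses classical tools. The order-disorder correlators are those of Kadanoff and Ceva \cite{KC}. The function $H$ obtained by integrating their squares was introduced by Smirnov \cite{Sm}, and its definition on general planar graphs can be found in \cite{CCK}. On critical isoradial graphs it is superharmonic on the faces \cite{Sm,CS}, and Duminil-Copin, Hongler and Nolin \cite{DHN} used this on the square lattice to bound correlations from below by harmonic measures. We use the fact that this half of the theory is a property of one face at a time. It needs no isoradial embedding and no condition at the vertices, and it survives on both sides of $\be_k$ with a controlled drift. All the facts about $H$ that we need are proved below.

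The questions of \cite{Be,BS1,ABH} were posed for percolation and self-avoiding walks, and we do not know of a printed statement of their Ising versions. We do not settle the problems of \cite{ABH} on bond percolation and on the connective constant. For these, Theorem~\ref{theo:main} gives only the weaker bounds of Corollary~\ref{cor:perco}.\\

\noindent\textbf{Outline.}
In Section~\ref{sec:barrier}, we define barriers and state the criterion. In Section~\ref{sec:geometry}, we construct barriers and deduce Theorem~\ref{theo:main}. In Section~\ref{sec:sharp}, we show that the constant is optimal and give some consequences. In Section~\ref{sec:proof}, we prove the criterion.

\section{A criterion for spontaneous magnetization}\label{sec:barrier}

\subsection{Tessellations and the Ising model}
Let $G$ be a $k$-tessellation, with vertex set $V$ and face set $F$. For an edge $e$ of a face $f$, we denote by $f_e$ the face on the other side of $e$. The \emph{dual} $G^*$ has vertex set $F$, and one edge across each edge of $G$. It is a connected planar graph with degrees between 3 and $k$, possibly with multiple edges. Connectivity of sets of faces, and the distance $\dist(f,g)$ between faces, always refer to $G^*$. The dual is \emph{nonamenable} if there is $c>0$ such that every finite set $A\subset F$ has at least $c|A|$ edges leaving it.

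For a finite set $\La\subset V$ and $\be>0$, we consider the configurations $\si\in\{-1,1\}^V$ equal to $1$ outside of $\La$, with probability proportional to
$$\exp\Big(\be\sum_{xy:\ \{x,y\}\cap\La\neq\emptyset}\si_x\si_y\Big),$$
where the sum is over edges. The expectation is denoted by $\langle\cdot\rangle^+_\La$. By the Griffiths inequalities, $\langle\si_v\rangle^+_\La$ is non-increasing in $\La$ and non-decreasing in $\be$. The \emph{magnetization} of $v$ is $m(v)=\inf_\La\langle\si_v\rangle^+_\La$. The tessellation is \emph{ordered} at $\be$ if $m(v)>0$ for some vertex $v$, in which case this holds for every vertex.

\subsection{Barriers}
For a function $u:F\to\mathbb{R}$ and a face $f$, we write
$$\Delta u(f)=\sum_{e}\big(u(f_e)-u(f)\big),\qquad |\nabla u|(f)=\sum_{e}\big|u(f_e)-u(f)\big|,$$
where the sums are over the edges of $f$. For $\eta\in(-1,1)$ we define
$$L_\eta u(f)=\Delta u(f)+\eta|\nabla u|(f)=\sum_e\psi_\eta\big(u(f_e)-u(f)\big),\qquad\text{where }\psi_\eta(x)=x+\eta|x|.$$
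The function $\psi_\eta$ is strictly increasing, and $\psi_\eta(cx)=c\,\psi_\eta(x)$ for $c\geq0$.

\begin{Def}
An \emph{$\eta$-barrier} is a function $u:F\to[0,1]$, not identically zero, which vanishes on an infinite connected set of faces and satisfies $L_\eta u\geq0$ at every face.
\end{Def}

\begin{remark}\label{rk:positive}
An $\eta$-barrier is an $\eta'$-barrier for all $\eta'\geq\eta$. Moreover, if a function $u$ satisfies $L_\eta u\geq0$ at the faces where $u>0$, then $u_+=\max(u,0)$ satisfies $L_\eta u_+\geq0$ everywhere. Indeed, taking the positive part can only increase the increments at a face where $u>0$, while at the other faces the increments of $u_+$ are non-negative.
\end{remark}

We now state the criterion from which all our results derive.

\begin{theo}\label{theo:barrier}
For each $k\geq3$ there exist $b\in(0,\be_k)$ and a continuous function $\eta:(b,\infty)\to(-1,1)$, having the sign of $\be-\be_k$, with the following property. If $\be>b$ and a $k$-tessellation has an $\eta(\be)$-barrier, then it is ordered at $\be$.
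\end{theo}

We defer the proof to Section~\ref{sec:proof}. In order to get Theorem~\ref{theo:main} it remains to find a $0$-barrier in case (i), an $\eta$-barrier for some $\eta<0$ in case (ii), and an $\eta$-barrier for every $\eta>0$ in case (iii).

\section{Barriers according to the geometry of the dual}\label{sec:geometry}

\subsection{Transient duals}
We use the following theorem of Benjamini and Schramm \cite{BS2}: \emph{every transient planar graph of bounded degree has a non-constant bounded harmonic function}. Multiple edges cause no difficulty, as one sees by subdividing every edge once.

\begin{lem}\label{lem:transient}
If $G^*$ is transient, then $G$ has a $0$-barrier.
\end{lem}

\begin{proof}
Let $h:F\to\mathbb{R}$ be bounded and non-constant with $\Delta h=0$, and let $\inf h<t<\sup h$. By the minimum principle, every connected component of the non-empty set $\{h<t\}$ is infinite. By Remark~\ref{rk:positive}, the function $u=(h-t)_+/(\sup h-t)$ is a $0$-barrier.
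\end{proof}

\subsection{Nonamenable duals}
Let $P$ be the transition matrix of the simple random walk on $G^*$. If $G^*$ is nonamenable, then the spectral radius $\rho$ of $P$ is less than 1, and $P^n(f,g)\leq\sqrt{k}\,\rho^n$ for all faces $f,g$ and all $n\geq0$; see \cite[Chapter 6]{LP}.

\begin{lem}\label{lem:nonamenable}
If $G^*$ is nonamenable, then $G$ has an $\eta$-barrier for $\eta=-(1-\sqrt\rho)/2$.
\end{lem}

\begin{proof}
Let $R=\{g_0,g_1,\ldots\}$ be a geodesic ray of $G^*$, and let
$$W(f)=\sum_{g\in R}\ \sum_{n\geq0}\rho^{-n/2}P^n(f,g).$$
The inner sum is at most $A\rho^{\dist(f,g)/2}$, where $A=\sqrt k/(1-\sqrt\rho)$. Since $R$ is geodesic, at most $2r+1$ of its faces are within distance $r$ of $f$. Hence
$$W(f)\leq A\sum_{r\geq\dist(f,R)}(2r+1)\rho^{r/2}.$$
There are faces arbitrarily far from $R$, for otherwise the balls of $G^*$ would grow linearly, contradicting nonamenability. Thus $W$ is finite, and $W<1$ at some face. Clearly $W\geq1$ on $R$.

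We have $W=\mathbf{1}_R+\rho^{-1/2}PW$, so that $PW\leq\sqrt\rho\,W$. This gives
$$\Delta W\leq-(1-\sqrt\rho)\deg\cdot W,\qquad|\nabla W|\leq\deg\cdot(PW+W)\leq2\deg\cdot W.$$
Therefore $L_\eta(1-W)=-\Delta W+\eta|\nabla W|\geq0$. By Remark~\ref{rk:positive}, the function $(1-W)_+$ is an $\eta$-barrier.
\end{proof}

\subsection{Wide tessellations and non-positive curvature}
We call $G$ \emph{wide} if there is a sequence of faces $(g_n)_{n\in\mathbb{Z}}$, consecutive ones being adjacent, such that
\begin{equation}\label{eq:wide}
\frac{\dist(g_{-m},g_n)}{\log(m+n)}\longrightarrow\infty\qquad\text{as }m+n\to\infty\text{ with }m,n\geq0.
\end{equation}

\begin{lem}\label{lem:wide}
A wide $k$-tessellation has an $\eta$-barrier for every $\eta\in(0,1)$.
\end{lem}

\begin{proof}
Let $\eps>0$ be given by $e^{2\eps}=(1+\eta)/(1-\eta)$, and let $K=1/\eps$. By \eqref{eq:wide} there is a constant $A$ such that $\dist(g_{-m},g_n)\geq2K\log(m+n+2)-A$ for all $m,n\geq0$. We define
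$$\varphi(f)=\inf_{m\geq0}\big(\dist(f,g_{-m})-K\log(m+2)\big).$$
This function is finite and 1-Lipschitz on $G^*$. For $m,n\geq0$ it satisfies
$$\varphi(g_{-m})\leq-K\log(m+2),\qquad\varphi(g_n)\geq K\log(n+2)-A.$$
We give the conductance $\exp\big(\eps(\varphi(f)+\varphi(f'))\big)$ to each edge of $G^*$ with endpoints $f,f'$. Let $R=\{g_{-m}:m\geq0\}$, which is an infinite connected set. Let $u(f)$ be the probability that the random walk on this network, started at $f$, never visits $R$.

We first show that $u$ is not identically zero. The edges at $g_{-m}$ have conductance $O(m^{-2})$, so that contracting $R$ gives a vertex of finite total conductance. The edges from $g_n$ to $g_{n+1}$ have resistance $O(n^{-2})$, and $\dist(g_n,R)\to\infty$. Hence the contracted network contains an infinite simple path of finite resistance, and it is transient by Rayleigh's monotonicity principle \cite[Chapter 2]{LP}. The walk started at the contracted vertex thus has a positive probability of never returning, so that $u>0$ at some neighbor of $R$.

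Now let $f\notin R$. The conductances at $f$ are within a factor $e^{2\eps}$ of each other, so they are proportional to some numbers $c_e\in[1-\eta,1+\eta]$. Since $\psi_\eta(x)\geq c_ex$ for all $x$, we get
$$L_\eta u(f)\geq\sum_ec_e\big(u(f_e)-u(f)\big)=0.$$
As $u$ vanishes on $R$, Remark~\ref{rk:positive} shows that it is an $\eta$-barrier.
\end{proof}

\begin{lem}\label{lem:cat}
A tessellation satisfying the hypothesis of Theorem~\ref{theo:main}(iii) is wide.
\end{lem}

\begin{proof}
We give each face the metric of a regular $k$-gon of side 1. The total angle at every vertex is at least $2\pi$, hence the resulting simply connected surface is a CAT(0) space \cite[Chapter II.5]{BH}. In such a space every local geodesic is a geodesic \cite[Chapter II.1]{BH}.

In some face, draw the segment joining the midpoints of two sides, chosen opposite if $k\in\{4,6\}$. Extend it straight in both directions. In each face that it crosses, this line again joins two such midpoints, by a segment of length at least $1/2$. In particular it meets no vertex, and it is a bi-infinite geodesic. Let $(g_n)_{n\in\mathbb{Z}}$ be the sequence of faces crossed. Since faces have diameter at most 2, we get $(m+n)/2\leq2(\dist(g_{-m},g_n)+1)$, which implies \eqref{eq:wide}.
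\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Since $\eta(\be_k)=0$, statement (i) follows from Theorem~\ref{theo:barrier} and Lemma~\ref{lem:transient}. In case (ii), continuity gives some $\be\in(b,\be_k)$ with $\eta(\be)\geq-(1-\sqrt\rho)/2$, and $G$ is ordered at $\be$ by Lemma~\ref{lem:nonamenable} and Remark~\ref{rk:positive}. Lastly, Lemma~\ref{lem:wide} shows that every wide $k$-tessellation is ordered at every $\be>\be_k$. Together with Lemma~\ref{lem:cat} this gives (iii).
\end{proof}

\section{Optimality of the constant, and consequences}\label{sec:sharp}

\subsection{Nonamenable triangulations with critical coupling close to $\be_3$}
The triangular lattice is not ordered at $\be_3$, so the transience hypothesis in Theorem~\ref{theo:main}(i) cannot be dropped. We now show that the constant in (i) and (ii) cannot be lowered.

\begin{prop}\label{prop:sharp}
For every $\be<\be_3$ there is a triangulation with vertex-degrees in $\{6,7\}$ which has a nonamenable (hence transient) dual and is not ordered at $\be$.
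\end{prop}

\begin{proof}
We use two classical facts. First, since $\be<\be_c(\TT)$, there is $c>0$ such that $\langle\si_x\si_y\rangle\leq e^{-cr}$ for vertices $x,y$ at distance $r$ in $\TT$ \cite{ABF,DT}. By the Griffiths inequalities the same bound holds for the model with free boundary conditions on a subgraph of $\TT$. Second, let $B$ be a finite set of vertices separating $v$ from infinity, and let $A$ be the subgraph induced by $B$ and the component of $v$. The Simon--Lieb inequality \cite{Lieb} gives
\begin{equation}\label{eq:simon}
m(v)\leq\sum_{x\in B}\langle\si_v\si_x\rangle_A\ m(x),
\end{equation}
where $\langle\cdot\rangle_A$ refers to free boundary conditions on $A$.

Choose $r$ such that $42r(r+1)e^{-cr}<1$, and let $N=3r+4$. Let $G$ be obtained from the 7-regular triangulation by subdividing each face regularly into $N^2$ triangles. Its dual is roughly isometric to the hyperbolic plane, hence nonamenable. The vertices of degree 7 are at mutual distance at least $N$. Every ball of radius $r+1$ lies in the union of the seven subdivided faces around one such vertex. In particular, a ball of radius $r$ containing no vertex of degree 7 is isomorphic to a ball of $\TT$.

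Let $M=\sup_vm(v)$. If $x$ is at distance more than $r$ from all vertices of degree 7, then \eqref{eq:simon} applied to the sphere of radius $r$ around $x$ gives $m(x)\leq6re^{-cr}M$. Any other vertex $v$ is separated from infinity by the sphere of radius $r+1$ around a vertex of degree 7. This sphere consists of $7(r+1)$ vertices of the previous kind, so that $m(v)\leq42r(r+1)e^{-cr}M$. Hence $M=0$.
\end{proof}

\begin{remark}
The converse of Theorem~\ref{theo:main}(i) is false. Insert a vertex of degree 3 in every face of $\TT$. The resulting triangulation has a recurrent dual. Summing over the new spins gives back $\TT$ with a strictly larger coupling, so this triangulation is ordered at $\be_3$. We do not know whether the converse holds for triangulations of minimum degree at least 6.
\end{remark}

\subsection{Bond percolation and self-avoiding walks}
Let $p_c(G)$ be the threshold of bond percolation. Let $\mu(G)=\limsup_nc_n^{1/n}$, where $c_n$ is the number of self-avoiding walks of length $n$ from a given vertex.

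\begin{cor}\label{cor:perco}
If a triangulation $G$ is wide or has a transient dual, then
$$p_c(G)\leq1-\frac1{\sqrt3}\qquad\text{and}\qquad\mu(G)\geq2+\sqrt3.$$
\end{cor}

\begin{proof}
We have shown that $G$ is ordered at every $\be>\be_3$. The magnetization $m(v)$ is the probability that $v$ is in an infinite cluster of the wired random-cluster measure with $q=2$ and $p=1-e^{-2\be}$. This measure is dominated by percolation with parameter $p$ \cite{Gr}, so that $p_c(G)\leq1-e^{-2\be}$.

By Fisher's inequality \cite{Fi}, $\langle\si_v\rangle^+_\La$ is at most the sum of $(\tanh\be)^{|\omega|}$ over the self-avoiding walks $\omega$ from $v$ stopped at their first exit from $\La$. Hence $m(v)>0$ implies $\mu(G)\tanh\be\geq1$. We conclude by letting $\be$ decrease to $\be_3$.
\end{proof}

\section{Proof of Theorem~\ref{theo:barrier} about barriers}\label{sec:proof}
The proof has four steps. We restrict the model to a disc and cut it along a path where the barrier vanishes (Section~\ref{sec:slit}). We define a function $H$ from the order-disorder correlators and bound its boundary values (Section~\ref{sec:H}). We show that $L_\eta H\leq0$ (Section~\ref{sec:local}). Lastly, we compare $H$ with the barrier (Section~\ref{sec:compare}).

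\subsection{A finite graph with a slit}\label{sec:slit}
Let $u$ be a barrier, and let $Z$ be an infinite connected component of the set $\{u=0\}$. Since $u$ is not identically zero, some face $g_0\in Z$ is adjacent to a face $f_0$ with $u(f_0)>0$. Let $o$ be a vertex incident to both $g_0$ and $f_0$. By K\H{o}nig's lemma there is an infinite simple path $g_0,g_1,g_2,\ldots$ of $G^*$ contained in $Z$.

Let $D$ be a closed disc bounded by a cycle of $G$ and containing $o$ in its interior, so that $D$ contains $f_0$ and $g_0$. Let $\La$ be the set of vertices in the interior of $D$. The set $\La$ can be made to contain any given finite set $\La_0$. Indeed, take a finite connected set of faces containing all the faces incident to $\La_0$. The union of their contours is 2-connected, so its outer boundary is a cycle.

Let $\hG$ be the finite map on the sphere obtained from the part of $G$ lying in $D$ by adding a vertex $w$ outside of $D$, joined to every vertex on the boundary of $D$. Its faces are the faces of $G$ in $D$, called \emph{inner}, and the triangles incident to $w$, called \emph{outer}. Let $n$ be the first index such that $g_n$ is not in $D$. The path $g_0,\ldots,g_n$ crosses $n$ edges of $\hG$, called \emph{slit edges}. The last one is on the boundary of $D$, and we denote by $t$ the outer face incident to it. The faces $g_0,\ldots,g_{n-1},t$ are called \emph{slit faces}.

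We consider the Ising model on $\hG$ with coupling $J_e=0$ on slit edges and $J_e=\be$ on the other edges. Its expectation is denoted by $\langle\cdot\rangle$ and its partition function by $\mathcal{Z}$. Note that all the edges of a non-slit face have coupling $\be$. Raising the couplings to $\be$ on the slit edges and to infinity on the edges at $w$, the Griffiths inequalities give
\begin{equation}\label{eq:griffiths}
0\leq\langle\si_o\si_w\rangle\leq\langle\si_o\rangle^+_\La.
\end{equation}

\subsection{The function $H$}\label{sec:H}
Let $\ga$ be a walk in the dual of $\hG$ from $g_0$ to a face $f$. For an edge $e$, we set $\eps_e=-1$ if $\ga$ crosses $e$ an odd number of times, and $\eps_e=1$ otherwise. For a vertex $v$ of $f$ we define
$$X_\ga(v)=\frac1{\mathcal{Z}}\sum_\si\si_v\si_w\exp\Big(\sum_{e=xy}\eps_eJ_e\,\si_x\si_y\Big).$$
For two walks from $g_0$ to $f$, the edges at which the signs differ form an even subgraph of the dual. By planarity these are the edges leaving some set $U$ of vertices. Flipping the spins in $U$ shows that the two values of $X_\ga(v)$ agree up to sign. Hence $X_\ga(v)^2$ depends only on $v$ and $f$, and we denote it by $Y(v,f)$.

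\begin{lem}\label{lem:H}
There is a function $H$ on the vertices and faces of $\hG$ such that $H(g_0)=0$, and $H(v)-H(f)=Y(v,f)$ whenever $v$ is incident to $f$. Moreover, let $\ga$ be a walk from $g_0$ to $f$, let $e=xy$ be an edge of $f$, and let $a=X_\ga(x)$ and $a'=X_\ga(y)$. Then
\begin{equation}\label{eq:increment}
H(f_e)-H(f)=-S_e^2\,(a^2+a'^2)+2\eps_eC_eS_e\,aa',
\end{equation}
where $C_e=\cosh(2J_e)$ and $S_e=\sinh(2J_e)$.
\end{lem}

\begin{proof}
Let $\ga'$ be the walk $\ga$ followed by the step across $e$. Passing from $\ga$ to $\ga'$ multiplies the weight of a configuration $\si$ by $\exp(-2\eps_eJ_e\si_x\si_y)=C_e-\eps_eS_e\si_x\si_y$. Hence
$$X_{\ga'}(x)=C_ea-\eps_eS_ea',\qquad X_{\ga'}(y)=C_ea'-\eps_eS_ea.$$
Since $C_e^2-S_e^2=1$, we get
$$Y(x,f_e)-Y(y,f_e)=a^2-a'^2=Y(x,f)-Y(y,f).$$
This says that the increments prescribed for $H$ add up to zero along the 4-cycle $x,f,y,f_e$. These 4-cycles bound the faces of the vertex-face incidence graph of $\hG$, which is a connected map on the sphere. Hence $H$ exists. Finally,
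$$H(f_e)-H(f)=Y(x,f)-Y(x,f_e)=a^2-(C_ea-\eps_eS_ea')^2,$$
which is \eqref{eq:increment}.
\end{proof}

We will use twice the following parity property. A walk from $g_0$ to a face $f\neq g_0$ crosses the contour of $f$ an odd number of times, so that
\begin{equation}\label{eq:parity}
\prod_{e\text{ edge of }f}\eps_e=-1.
\end{equation}

\begin{lem}\label{lem:boundary}
The function $H$ vanishes on the slit faces, and $H(f)\geq\tanh^3\be$ for every outer face $f\neq t$. Moreover $\langle\si_o\si_w\rangle^2\geq H(f_0)$.
\end{lem}

\begin{proof}
By \eqref{eq:increment}, $H$ does not change across an edge of coupling 0, so it vanishes on the slit faces. The empty walk gives $H(o)=Y(o,g_0)=\langle\si_o\si_w\rangle^2$, and $H(o)-H(f_0)=Y(o,f_0)\geq0$. This proves the last statement. The walk along the slit crosses only edges of coupling 0, hence $Y(w,t)=1$ and $H(w)=1$.

Now let $f\neq t$ be an outer face and let $\ga$ be a walk from $g_0$ to $f$. We have $H(f)=1-X_\ga(w)^2$. With $p_e=1-e^{-2J_e}$, the weight of an edge $e=xy$ can be written as
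$$e^{\eps_eJ_e\si_x\si_y}=e^{J_e}\big((1-p_e)+p_e\mathbf{1}_{\si_x\si_y=\eps_e}\big).$$
We expand the product over the edges, and call \emph{open} the edges where the second term is chosen. The conditions $\si_x\si_y=\eps_e$ on the open edges have no solution if some open cycle has sign product $-1$. Otherwise they have $2^{\kappa}$ solutions, where $\kappa$ is the number of open clusters. Hence $X_\ga(w)$ is the probability that no open cycle has sign product $-1$, in the random-cluster model on $\hG$ with parameters $(p_e)$ and $q=2$.

In this model an edge of coupling $\be$ is open with conditional probability at least $p_e/(2-p_e)=\tanh\be$, whatever the states of the other edges. By \eqref{eq:parity}, the contour of the triangle $f$ has sign product $-1$. Thus $0\leq X_\ga(w)\leq1-\tanh^3\be$, and $H(f)\geq\tanh^3\be$.
\end{proof}

\subsection{The inequality at a face}\label{sec:local}
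We now define the function $\eta$. The operators $\Delta$, $|\nabla\cdot|$ and $L_\eta$ are taken in the dual of $\hG$.

\begin{lem}\label{lem:local}
There exist $b$ and $\eta$ as in Theorem~\ref{theo:barrier}, depending only on $k$, such that for $\be>b$ we have $L_{\eta(\be)}H(f)\leq0$ at every inner non-slit face $f$.
\end{lem}

\begin{proof}
Let $C=\cosh(2\be)$ and $S=\sinh(2\be)$. Let $v_1,\ldots,v_j$ be the vertices of $f$ in cyclic order, where $3\leq j\leq k$ and indices are taken modulo $j$. Fix a walk $\ga$ from $g_0$ to $f$. Let $a_i=X_\ga(v_i)$, let $\eps_i$ be the sign of the edge $v_iv_{i+1}$, and let $Q=\sum_ia_i^2$. By \eqref{eq:increment}, the increments of $H$ at $f$ are
$$d_i=-S^2(a_i^2+a_{i+1}^2)+2\eps_iCS\,a_ia_{i+1},$$
and $\prod_i\eps_i=-1$ by \eqref{eq:parity}.

\begin{claim}\label{claim:sum}
We have $\sum_id_i\leq-\theta(\be)\,Q$, where $\theta(\be)=2S\big(S-C\cos(\pi/k)\big)$.
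\end{claim}

After changing the signs of some $a_i$, the sum $\sum_i\eps_ia_ia_{i+1}$ becomes $\sum_{i=1}^jx_ix_{i+1}$, where $(x_i)_{i\in\mathbb{Z}}$ satisfies $x_{i+j}=-x_i$. On such sequences, the symmetric operator $(x_i)\mapsto\big((x_{i-1}+x_{i+1})/2\big)$ has eigenvalues $\cos((2\ell+1)\pi/j)$ for $\ell=0,\ldots,j-1$. Hence
$$\sum_i\eps_ia_ia_{i+1}\leq\cos(\pi/j)\,Q\leq\cos(\pi/k)\,Q.$$
Since $\sum_id_i=-2S^2Q+2CS\sum_i\eps_ia_ia_{i+1}$, this proves Claim~\ref{claim:sum}.

\begin{claim}\label{claim:gradient}
We have $\sum_i|d_i|\leq2S(S+C)\,Q$. Moreover there is $c>0$, depending only on $k$, such that $\sum_i|d_i|\geq cQ$ whenever $\be\in[\be_k/2,\be_k]$.
\end{claim}

The upper bound follows from $2|a_ia_{i+1}|\leq a_i^2+a_{i+1}^2$. For the lower bound, by homogeneity and compactness it suffices to show that the $d_i$ cannot all vanish when $Q>0$. Suppose that they do, so that $2\eps_iCa_ia_{i+1}=S(a_i^2+a_{i+1}^2)$ for all $i$. If one $a_i$ is zero then they all are, which is excluded. Thus $\eps_ia_ia_{i+1}>0$ for all $i$. Taking the product over $i$ gives $\prod_i\eps_i>0$, a contradiction. This proves Claim~\ref{claim:gradient}.

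By \eqref{eq:betak}, $\theta(\be)$ has the sign of $\be-\be_k$. We set
$$\eta(\be)=\frac{\theta(\be)}{2S(S+C)}\quad\text{for }\be\geq\be_k,\qquad\qquad\eta(\be)=\frac{\theta(\be)}{c}\quad\text{for }\be_k/2\leq\be<\be_k.$$
This function is continuous and less than 1, and it is greater than $-1$ on $(b,\infty)$ for some $b\in[\be_k/2,\be_k)$. In both ranges, Claim~\ref{claim:gradient} gives $\eta(\be)\sum_i|d_i|\leq\theta(\be)Q$. Adding the inequality of Claim~\ref{claim:sum}, we obtain $L_{\eta(\be)}H(f)\leq0$.
\end{proof}

\subsection{Comparison with the barrier}\label{sec:compare}
Let $\be>b$, let $\eta=\eta(\be)$, and suppose that $u$ is an $\eta$-barrier. We define $\hu$ on the faces of $\hG$ by $\hu=u$ on the inner faces, $\hu(t)=0$, and $\hu=1$ on the other outer faces. An inner non-slit face $f$ is not adjacent to $t$. Hence its increments for $\hu$ are at least its increments for $u$, and $L_\eta\hu(f)\geq0$.

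Let $\tau=\tanh^3\be$. We claim that $H\geq\tau\hu$ on all faces. By Lemma~\ref{lem:boundary} this holds on the slit faces and on the outer faces. Suppose that the minimum of $H-\tau\hu$ is negative, and let $f$ be a face where it is attained. Then $f$ is an inner non-slit face, and
$$H(f_e)-H(f)\geq\tau\big(\hu(f_e)-\hu(f)\big)$$
for every edge $e$ of $f$. Applying $\psi_\eta$, summing over $e$ and using Lemma~\ref{lem:local}, we get
$$0\geq L_\eta H(f)\geq\tau L_\eta\hu(f)\geq0.$$
Since $\psi_\eta$ is strictly increasing, equality holds for every $e$. Thus the minimum is also attained at every neighbor of $f$. By connectivity it is attained at $g_0$, where $H-\tau\hu=0$. This contradiction proves the claim.

Combining the claim with \eqref{eq:griffiths} and Lemma~\ref{lem:boundary} gives
$$\big(\langle\si_o\rangle^+_\La\big)^2\geq\langle\si_o\si_w\rangle^2\geq H(f_0)\geq u(f_0)\tanh^3\be.$$
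The right-hand side is positive and does not depend on the disc $D$. Since $\La$ can be taken arbitrarily large, we obtain $m(o)^2\geq u(f_0)\tanh^3\be>0$. Hence $G$ is ordered at $\be$, and Theorem~\ref{theo:barrier} is proved.\qed

\end{document}
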